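\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\B}{\mathsf B}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}\newcommand{\fl}{\mathfrak l}\newcommand{\fa}{\mathfrak a}
\newcommand{\so}{\mathfrak{so}}\newcommand{\cC}{\mathcal C}\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
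\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}

\title[Components of real character varieties]{The components of real character varieties and the classification of higher Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the connected components of the space of representations of a closed surface group in any connected simple real Lie group. The components that do not consist of $\Theta$-positive representations are classified by the topological type of the flat bundle. The positive components are exactly the Cayley components. A component consists of discrete and faithful representations only if it is positive or maximal. This proves the four conjectures of Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira, and confirms the list of higher Teichm\"uller spaces predicted by Guichard and Wienhard.
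\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$. Throughout, $G$ is a Lie group whose Lie algebra $\fg_\R$ is simple and noncompact. We study the connected components of $\Hom(\pi,G)$.

If $G$ is connected, lift the images of standard generators $a_i,b_i$ to the universal cover and multiply their commutators. This gives a locally constant invariant $o(\rho)\in\pi_1G$, the topological type of the flat bundle. If $G$ is Hermitian of real rank $r$, the Toledo homomorphism $\tau\colon\pi_1G\to\mathbb Q$ satisfies the Milnor--Wood inequality $|\tau(o(\rho))|\le r(2g-2)$. In case of equality $\rho$ is called \emph{maximal}. We call $\rho$ \emph{positive} if $\Ad\circ\rho$ is $\Theta$-positive for some $\Theta$, in the sense of Guichard and Wienhard \cite{GW,GLW}.

\subsection*{Previous results}
The invariant $o$ classifies components for compact groups \cite{Ra,AB} and for complex groups \cite{Li}. Goldman \cite{Go} treated the covers of $\mathrm{PSL}_2\R$. Hitchin \cite{Hi1,Hi2} introduced the method of minimizing the energy on the Higgs moduli space, treated $\mathrm{PSL}_n\R$, and found components that $o$ does not detect. Bradlow, Garc\'ia-Prada and Gothen studied moduli of holomorphic triples \cite{BGG1} in order to treat $\mathrm{PU}(p,q)$ \cite{BGG2}. That case was completed with Heinloth in \cite{BGGH}. Further families were then handled one at a time, notably $\mathrm{SO}(p,q)$ with $2<p\le q$ \cite{SOpq}.

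Positive representations are discrete and faithful, and they fill whole components \cite{GLW,BP,BGLPW}. The same holds for maximal representations \cite{BIW}. Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{Cay} constructed \emph{Cayley components} from \emph{magical} $\mathfrak{sl}_2$-triples. In their introduction they make four conjectures, the first two in line with those of Guichard and Wienhard \cite{GW,Wi}:
\begin{enumerate}
\item The positive components are exactly the Cayley components.
\item The \emph{higher Teichm\"uller spaces}, meaning the components that consist of discrete and faithful representations, are exactly the Cayley components and the maximal components.
\item Components that are not higher Teichm\"uller spaces are determined by their topological type.
\item Components that are neither Cayley nor maximal are determined by their topological type.
\end{enumerate}
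They record the positivity of Cayley components as known. They list as open the groups $\mathrm{Sp}_{2n}\R$ ($n>2$), $\mathrm{SO}^*(2n)$, $\mathrm{SO}(2,n)$ ($n>3$) and all real forms of exceptional type.

\subsection*{New results}

\begin{thmA}\label{A}
Let $G$ be connected, with arbitrary centre. Then $o$ is a bijection from the set of non-positive components of $\Hom(\pi,G)$ onto
\[
\begin{cases}
\pi_1G&\text{if $G$ is not Hermitian,}\\
\{c\in\pi_1G:|\tau(c)|<r(2g-2)\}&\text{if $G$ is Hermitian of tube type,}\\
\{c\in\pi_1G:|\tau(c)|\le r(2g-2)\}&\text{if $G$ is Hermitian, not of tube type.}
\end{cases}
\]
\end{thmA}

\begin{thmA}\label{B}
Let $G$ be connected with finite centre. For a component $\cC$ of $\Hom(\pi,G)$ the following are equivalent: \textup{(i)} every $\rho\in\cC$ is faithful; \textup{(ii)} every $\rho\in\cC$ has discrete image; \textup{(iii)} $\cC$ is positive or maximal.
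\end{thmA}

Call $G$ \emph{admissible} if it is an open subgroup of a real form of a connected complex semisimple group $G_\C$. This includes the connected adjoint groups and the possibly disconnected groups of \cite{Cay}.

\begin{thmA}\label{C}
Conjectures \textup{(1)--(4)} hold for the character variety of every admissible group.
\end{thmA}

\begin{corA}\label{D}
For the connected adjoint exceptional real groups the numbers of components are as follows.
\[
\begin{array}{l|cccccc}
&G_{2(2)}&F_{4(4)}&F_{4(-20)}&E_{6(6)}&E_{6(2)}&E_{6(-14)}\\\hline
\text{non-positive}&2&2&1&2&6&12g-11\\
\text{positive}&1&3&0&1&3&0\\[6pt]
&E_{6(-26)}&E_{7(7)}&E_{7(-5)}&E_{7(-25)}&E_{8(8)}&E_{8(-24)}\\\hline
\text{non-positive}&1&4&4&12g-13&2&2\\
\text{positive}&0&2&2&2&1&1
\end{array}
\]
The total number of components is $6\cdot2^{2g}+2n(g-1)-1$ for $\mathrm{Sp}_{2n}\R$ $(n\ge3)$, $4\lfloor n/2\rfloor(g-1)+1$ for $\mathrm{SO}^*(2n)$ $(n\ge3)$, and $2^{2g+2}+8g-10$ for $\mathrm{SO}_0(2,n)$ $(n\ge4)$.
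\end{corA}

These results rest on a trichotomy. Fix a Riemann surface structure $X$ on $\Sigma$.

\begin{thmA}\label{E}
Let $G$ be admissible. Every component of $\Hom(\pi,G)$ contains a reductive representation $\rho$ of one of the following types.
\begin{itemize}
\item[(I)] The image of $\rho$ lies in a compact subgroup.
\item[(II)] $G$ is Hermitian, $\rho(\pi)\subset G^0$, and there is a nonconstant $\rho$-equivariant map from $\widetilde X$ to the symmetric space that is holomorphic or antiholomorphic.
\item[(III)] $\rho$ lies in a Cayley component. Unless $\fg_\R\cong\so(p,p+1)$, it is twisted Fuchsian in the sense of Section~\ref{s:cayley}.
\end{itemize}
\end{thmA}

\subsection*{Method}
We follow Hitchin in minimizing the energy. The main difficulty has been that minima can be singular points, and these were analysed separately for each group. In Section~\ref{s:energy} we choose a minimizer with abelian centralizer and use Farkas' lemma to correct its Hodge grading. The corrected grading satisfies the criterion known at smooth minima. (A convexity condition on the weights of a centralizer also appears in the work of Kim and Pansu \cite{KP}.) Section~\ref{s:lie} solves this criterion by a uniform Lie-theoretic argument. Section~\ref{s:hol} proves connectedness of the type (II) locus, which for $\mathrm{PU}(p,q)$ is given by the holomorphic triples of \cite{BGG1} with parameter $2g-2$. Section~\ref{s:ell} constructs representations that send a simple closed curve to an elliptic element.

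\section{Background}

Let $G$ be admissible. Let $K$ be a maximal compact subgroup, $H$ its complexification, and $\fg_\R=\fk\oplus\fp$ the Cartan decomposition. Write $\fg=\fh\oplus\fm$ for the complexification, $\theta$ for the complex linear Cartan involution, $\B$ for the Killing form, and $x\mapsto\bar x$ for conjugation with respect to $\fg_\R$. The only $\theta$-stable ideals of $\fg$ are $0$ and $\fg$.

\subsection{Higgs bundles}
A representation $\rho$ with an equivariant map $\widetilde X\to G/K$ amounts to a principal $K$-bundle with a flat $G$-connection $D=\nabla+\psi$. Here $\nabla$ is a $K$-connection and $\psi$ is a $\fp$-valued $1$-form. The \emph{energy} is $\|\psi\|^2_{L^2}$. Write $\psi=\varphi+\bar\varphi$ with $\varphi$ of type $(1,0)$. If the map is harmonic, we obtain a \emph{$G$-Higgs bundle}: a holomorphic $H$-bundle $E$ with $\varphi\in H^0(E(\fm)\otimes K_X)$. We use the following standard facts \cite{Co,Hi1,Hi2,Si,GGM1,Sch}.
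\begin{itemize}
\item[(F1)] A harmonic map exists if and only if $\rho$ is reductive, and it minimizes energy. This identifies the character variety homeomorphically with the moduli space $\mathcal M(G)$ of polystable $G$-Higgs bundles. The energy is continuous and proper on it.
\item[(F2)] Semistability is Zariski open, and a family of semistable $G$-Higgs bundles induces a morphism to $\mathcal M(G)$. If $(E,\varphi)$ is semistable, then $(E(\fg),\ad\varphi)$ is a semistable Higgs vector bundle of degree $0$.
\end{itemize}

The next lemma is a form of the Euler characteristic estimates of \cite[\S4]{BGG1} and \cite{BGG2}.

\begin{lemma}\label{chi}
Let $(E,\varphi)$ be semistable. Suppose $E(\fg)=A_1\oplus A_2=A_1'\oplus A_2'$ holomorphically, with $\ad\varphi(A_i)\subset A_i'\otimes K_X$. Let $I$ be the kernel, and $Q$ the cokernel modulo torsion, of $\ad\varphi\colon A_1\to A_1'\otimes K_X$. Then $\chi(I)\le-(g-1)\rk I$ and $\chi(Q)\ge(g-1)\rk Q$.
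\end{lemma}
\begin{proof}
With zero Higgs fields, $I$ is a Higgs subbundle and $Q\otimes K_X^{-1}$ is a Higgs quotient of $E(\fg)$. So $\deg I\le0$ and $\deg Q\ge(2g-2)\rk Q$. Apply Riemann--Roch.
\end{proof}

\subsection{Cayley components and positivity}\label{s:cayley}
An $\mathfrak{sl}_2$-triple $(e,h,f)$ is \emph{normal} if $h\in\fh$ and $e,f\in\fm$. A normal triple is \emph{magical} if its centralizer $\fc$ lies in $\fh$ and all highest weight vectors of positive weight lie in $\fm$. This says that $\theta$ is the involution attached to the triple in \cite{Cay}. It cannot happen if $\fg_\R$ has a complex structure, since that structure sends $e$ to a highest weight vector in $\fh$.

Let $C\subset H$ be the centralizer of a magical triple and let $\fm^f=\fm\cap\ker\ad f$. Given a $C$-bundle $E_C$, let $E$ be induced from $E_C\times K_X^{1/2}$ by the homomorphism $C\times\C^*\to H$, $(c,t)\mapsto c\,t^{-h}$. Then $e$ defines a section of $E(\fm)\otimes K_X$. A Higgs bundle $(E,e+q)$ with $q$ valued in $\fm^f$ is said to have \emph{Slodowy form}. A representation is \emph{twisted Fuchsian} if it is the product of a Fuchsian representation into the real $\mathfrak{sl}_2$-subgroup of a magical triple and a representation into its compact centralizer.
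\begin{itemize}
\item[(F3)] \cite[Theorems A, B, C]{Cay}. The map $(E_C,q)\mapsto(E,e+q)$ induces an injective, open and closed map from the moduli space of polystable pairs $(E_C,q)$ to $\mathcal M(G)$. The components of its image are the \emph{Cayley components}. They contain no representation of type (I). Magical triples exist exactly when $\Theta$-positive structures do: for split forms, Hermitian forms of tube type, $\so(p,q)$ with $p,q\ge2$, and the quaternionic forms of $F_4,E_6,E_7,E_8$. In this classification $\fc$ has zero centre unless $\fg_\R\cong\so(p,p+1)$.
\item[(F4)] Positive representations are discrete and faithful and form a union of components \cite{GLW,BGLPW}. Twisted Fuchsian representations are positive \cite[Theorem E]{Cay}. Maximal representations are discrete and faithful, and in tube type they are positive \cite{BIW}. Cayley components are positive for Hermitian groups \cite{BIW,FG} and for $\so(p,p+1)$ \cite{SOpq,BP}.
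\end{itemize}
For a proper open subgroup of a real form, Cayley components are defined by pulling back from the full real form.

\begin{remark}\label{slod}
Every semistable Higgs bundle of Slodowy form defines a point of a Cayley component. Indeed, $\fc$ commutes with $e$ and is orthogonal to $h$, so a parabolic reduction destabilizing $(E_C,q)$ would extend to one destabilizing $(E,e+q)$. Thus $(E_C,q)$ is semistable, and we may degenerate it to a polystable pair without changing the point of $\mathcal M(G)$. If $q=0$, the polystable $C$-bundle is flat unitary, and the point is twisted Fuchsian.
\end{remark}

\subsection{Hermitian groups}\label{s:herm}
See \cite{Wo,BGR} for the following. The group $G$ is Hermitian when $\fh$ has nonzero centre. The centre is then spanned by an element $z$ with eigenvalues $\pm1$ on $\fm=\fm^+\oplus\fm^-$. Type (II) means that $\varphi\ne0$ takes values in $\fm^+$ or in $\fm^-$.

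Let $G$ be connected and adjoint. Let $\gamma_1,\dots,\gamma_r$ be Harish-Chandra's strongly orthogonal roots in $\fm^+$, with triples $(e_i,h_i,\bar e_i)$. Their sum $(e,h,f)$ is the \emph{diagonal triple}. The group $H$ contains the scalars of $\fm^+$ and has finitely many orbits on $\fm^+$. The orbit $O=H\cdot e$ is open.

If $G$ is not of tube type, then $\fg_\R$ is $\mathfrak{su}(p,q)$ with $p<q$, $\so^*(4r+2)$ or $\mathfrak e_{6(-14)}$. The complement of $O$ has codimension $q-p+1$, $3$ or $5$ respectively. So $O$ is $2$-connected.

In tube type $h=2z$, and the diagonal triple is magical. The complement of $O$ is the zero set of a relative invariant $\det$ with $\det(\sum t_ie_i)=\prod t_i$. It is the closure of $O'=H\cdot(e_1+\dots+e_{r-1})$. The fibre of $\det\colon O\to\C^*$ has the homotopy type of
\[
\mathrm{SU}(r)/\mathrm{SO}(r),\quad \mathrm{SU}(r),\quad \mathrm{SU}(2r)/\mathrm{Sp}(r),\quad S^{m-1},\quad E_6/F_4
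\]
for $\mathfrak{sp}_{2r}\R$, $\mathfrak{su}(r,r)$, $\so^*(4r)$, $\so(2,m)$ with $m\ge4$, and $\mathfrak e_{7(-25)}$ respectively. Hence $\det$ induces $\pi_1O\cong\Z$, and $\pi_2O=0$ unless $\fg_\R\cong\mathfrak{sp}_{2r}\R$ with $r\ge2$.

Let $\widetilde K\subset\widetilde G$ be the universal covers, and let $\widetilde Z=\pi_1G\subset\widetilde K$ be the centre of $\widetilde G$. It has rank one. Put $R(t)=\exp(\pi i t h)\in\widetilde K$. The Toledo homomorphism is the continuous homomorphism $\tau\colon\widetilde K\to\R$ with $\tau(R(t))=rt$. It is rational on $\widetilde Z$.
\begin{itemize}
\item[(F5)] $\tau(o(\rho))$ is a fixed nonzero multiple of $\|\varphi^+\|^2-\|\varphi^-\|^2$. In tube type, if $(E,\varphi)$ is semistable and $\varphi$ is $\fm^+$-valued, then $\det\varphi$ is a section of a line bundle of degree $r(2g-2)-|\tau|$. If this degree is $0$, then $\varphi$ lies in $O$ at every point \cite{BGR}.
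\end{itemize}

\section{Energy minimizers}\label{s:energy}

\begin{proposition}\label{min}
Every component $\cC$ of $\Hom(\pi,G)$ contains a reductive representation whose Higgs bundle has the following property. There is a $\nabla$-parallel $i\fk$-valued section $\zeta$ with $[\zeta,\varphi]=\varphi$ such that
\begin{equation}\label{crit}
\ad\varphi\colon E(\fh)_k\longrightarrow E(\fm)_{k+1}\otimes K_X
\end{equation}
is an isomorphism of vector bundles for every real $k>0$. Subscripts denote eigenbundles of $\ad\zeta$.
\end{proposition}

At smooth minima this is the criterion of Hitchin and of \cite{BGG2}. Here no smoothness is assumed.

Consider all pairs consisting of some $\rho\in\cC$ and a smooth equivariant map. Horospherical projection onto the symmetric space of a Levi subgroup is $1$-Lipschitz. So replacing $\rho$ by its semisimplification, which lies in $\cC$, does not increase the infimum of the energy. By (F1) the infimum over all pairs is attained. Among the minimizers $D=\nabla+\psi$, choose one for which the Lie algebra $\fz$ of $D$-parallel real sections of the adjoint bundle has \emph{least dimension}.

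The map is harmonic, so $D^*\psi=0$ and $D{*\psi}=0$. On $\fg$-valued forms use the Hermitian product $\langle a,b\rangle=-\int\B(a\wedge*\theta\bar b)$. Put
\[
D''=\nabla^{0,1}+\ad\varphi,\qquad D'=\nabla^{1,0}+\ad\bar\varphi,\qquad \delta=D''-D'.
\]
These are derivations of square zero. The K\"ahler identities \cite[\S\S1--2]{Si} give $D^*=i[\Lambda,\delta]$ and $\Delta_D=2\Delta_{D'}=2\Delta_{D''}$. Let $\Pi$ be the harmonic projection and $\mathbb G$ the Green operator of $\Delta_D$.

Let $\iota$ act on $(p,q)$-forms as $(-1)^p\theta$. It is a unitary involution commuting with $D''$, hence with the Laplacian. If $y\in\fz$, then $D'y=D''y=0$, so $\nabla y=0$ and $[\psi,y]=0$. Thus $\fz=\fz_\fk\oplus\fz_\fp$ is $\theta$-stable. Since $(\ad y)^*=-\ad\theta y$, the operator $\ad y$ commutes with $D$, $D^*$, $\Pi$ and $\mathbb G$.

\begin{lemma}\label{ab}
The algebra $\fz$ is abelian.
\end{lemma}
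\begin{proof}
Let $y\in\fz_\fk$ and let $\omega$ be a closed, non-exact real $1$-form. The connection $D+t\omega y$ is flat and has the same $\psi$, so it is again a minimizer. It preserves the subbundle spanned by $\fz$ and its orthogonal complement. For small $t\neq0$ the complement has no nonzero parallel section, by semicontinuity. The parallel sections of the first subbundle form the centralizer of $y$ in $\fz$. By our choice of $D$, the element $y$ is central in $\fz$. Then $[\fz_\fp,\fz_\fp]\subset\fz_\fk$ is $\B$-orthogonal to $\fz_\fk$, so it vanishes.
\end{proof}

The next lemma is a case of the theorem of Goldman and Millson \cite{GM}. We include the short proof.

\begin{lemma}\label{arc}
Let $\eta$ be a real harmonic $1$-form with $\int\B([y,\eta]\wedge\eta)=0$ for all $y\in\fz$. Then there is a path of flat $G$-connections $D+\eta_t$, for small $|t|$, with $\eta_t=t\eta+O(t^2)$.
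\end{lemma}
\begin{proof}
The hypothesis says $\Pi[\eta\wedge\eta]=0$. The implicit function theorem and elliptic regularity give smooth real solutions of
$\eta_t=t\eta-\frac12D^*\mathbb G[\eta_t\wedge\eta_t]$.
The curvature of $D+\eta_t$ is then $\frac12\Pi[\eta_t\wedge\eta_t]$. On $2$-forms $D^*=-i\delta\Lambda$, so $\eta_t-t\eta$ is $\delta$-exact. As $\delta\eta=0$, the form $[\eta_t\wedge\eta_t]-t^2[\eta\wedge\eta]$ is $\delta$-exact too. It is therefore killed by $\Pi$.
\end{proof}

\begin{lemma}\label{J}
There is a $\nabla$-parallel $i\fk$-valued section $\zeta$ commuting with $\fz$ such that $[\zeta,\varphi]=\varphi$ and $D(i\zeta)=*\psi$.
\end{lemma}
\begin{proof}
The form $\eta=\Pi\psi$ commutes with $\fz$, so Lemma~\ref{arc} applies to it. The derivative of the energy along the resulting path is $2\langle\eta,\psi\rangle=2\|\eta\|^2$. Hence $\Pi\psi=0$. So $\int\B(\eta'\wedge*\psi)=\langle\eta',\psi\rangle=0$ for all harmonic $\eta'$, and the closed form $*\psi$ is exact by Poincar\'e duality.

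Thus $*\psi=DJ$ with $J=\mathbb GD^*{*\psi}=-\mathbb G{*[\psi\wedge\psi]}$. The section $J$ commutes with $\fz$. It is $\fk$-valued because $\mathbb G$ commutes with $\iota$. The $\fk$- and $\fp$-parts of $DJ=*\psi$ read $\nabla J=0$ and $[\psi,J]=*\psi$. Since $*\varphi=-i\varphi$, we can take $\zeta=-iJ$.
\end{proof}

Let $V$ be the space of $\iota$-invariant harmonic $1$-forms. Its elements are $v=\alpha+\beta$, with $\alpha$ an $\fh$-valued $(0,1)$-form and $\beta$ an $\fm$-valued $(1,0)$-form. Let $N$ act on $(p,q)$-forms as $\ad\zeta-p$. It is self-adjoint and commutes with $D''$ and $\iota$, so it acts on $V$. By Hodge theory, its eigenspace $V_k$ is the first hypercohomology of the two-term complex \eqref{crit}.

\begin{lemma}\label{hess}
Put $\fa=i\fz_\fk$. Suppose $v\in V$ satisfies
\begin{equation}\label{constr}
\langle[\xi,v],v\rangle=0\quad(\xi\in\fa),\qquad \int\B([y,v]\wedge v)=0\quad(y\in\fz_\fp).
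\end{equation}
Then $\langle Nv,v\rangle\le0$.
\end{lemma}
\begin{proof}
For $\iota$-invariant $1$-forms $v,w$ we have $\B(v\wedge w)=0$ and $\langle v,w\rangle=i\int\B(v\wedge\bar w)$. Put $\eta=v+\bar v$. For any $i\fk$-valued section $\xi$ and any $\fp$-valued section $y$ it follows that
\begin{equation}\label{pair}
\int\B([i\xi,\eta]\wedge\eta)=2\langle[\xi,v],v\rangle,\qquad
\int\B([y,\eta]\wedge\eta)=2\operatorname{Re}\int\B([y,v]\wedge v).
\end{equation}
So Lemma~\ref{arc} applies to $\eta$. By Stokes' theorem and the flatness of $D+\eta_t$,
\[
2\langle\eta_t,\psi\rangle=2\int\B(\eta_t\wedge D(i\zeta))=2\int\B(D\eta_t,i\zeta)=-\int\B([i\zeta,\eta_t]\wedge\eta_t).
\]
The $\fp$-part of $\eta$ is $\beta+\bar\beta$. Using \eqref{pair} with $\xi=\zeta$, the energy changes by
\[
t^2\bigl(2\|\beta\|^2-2\langle[\zeta,v],v\rangle\bigr)+O(t^3)=-2t^2\langle Nv,v\rangle+O(t^3).
\]
This must be nonnegative.
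\end{proof}

\begin{proof}[Proof of Proposition~\ref{min}]
By Lemmas~\ref{ab} and~\ref{J}, $N$ and $\ad\fa$ are commuting self-adjoint operators on $V$. Let $\mathcal W\subset\R\times\fa^*$ be the set of their joint eigenvalues $(k,\lambda)$. We claim that some $\xi\in\fa$ satisfies $k+\lambda(\xi)\le0$ for all $(k,\lambda)\in\mathcal W$.

Suppose not. By Farkas' lemma there are distinct $(k_j,\lambda_j)\in\mathcal W$ and numbers $m_j>0$ with
\begin{equation}\label{farkas}
\textstyle\sum m_j\lambda_j=0,\qquad \sum m_jk_j>0.
\end{equation}
Take such a relation with the fewest terms. Then $(k_j,\lambda_j)+(k_l,\lambda_l)\ne(-1,0)$ for all $j,l$. Otherwise we could subtract $\min(m_j,m_l)$ from both coefficients, or delete the term if $j=l$, and obtain a shorter relation \eqref{farkas}.

Choose unit eigenvectors $v_j$ for these eigenvalues and put $v=\sum\sqrt{m_j}\,v_j$. The first condition in \eqref{constr} follows from \eqref{farkas}. Each $y\in\fz_\fp$ commutes with $\zeta$ and $\fa$. By invariance of $\B$, the integral $\int\B([y,v_j]\wedge v_l)$ therefore vanishes unless $k_j+k_l=-1$ and $\lambda_j+\lambda_l=0$. So the second condition holds as well. But $\langle Nv,v\rangle=\sum m_jk_j>0$, contradicting Lemma~\ref{hess}. This proves the claim.

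Replace $\zeta$ by $\zeta+\xi$. It is still parallel and satisfies $[\zeta,\varphi]=\varphi$, and now $V_k=0$ for all $k>0$. For these $k$ the complex \eqref{crit} has Euler characteristic $\dim\HH^0+\dim\HH^2\ge0$. By Lemma~\ref{chi}, this Euler characteristic is at most $-(g-1)(\rk I+\rk Q)-\ell$, where $\ell$ is the length of the torsion of the cokernel. So the kernel and the cokernel vanish.
\end{proof}

\section{Solving the criterion}\label{s:lie}

Fix $\zeta\in i\fk$. Subscripts denote its eigenspaces, and $H_0$ is its centralizer in $H$. Assume that $\fm_1\ne0$ and that
\[
\Omega=\{e\in\fm_1:\ \ad e\colon\fh_k\to\fm_{k+1}\text{ is bijective for all }k>0\}
\]
is nonempty. It is the nonvanishing locus of a product of determinants. So it is an affine open cone in $\fm_1$, stable under the reductive group $H_0$.

A nonzero $e\in\Omega$ is nilpotent. By the graded Jacobson--Morozov theorem it lies in an \emph{adapted} triple, one with $h\in\fh_0$ and $f\in\fm_{-1}$. Then $s=\zeta-h/2$ commutes with the triple and is semisimple with real eigenvalues.

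A \emph{string} for a normal triple is a $\theta$-stable irreducible submodule of $\fg$. It has a highest weight $j\ge0$, and we call it even or odd as $j$ is. Its \emph{sign} $\epsilon$ is the eigenvalue of $\theta$ on its highest vector. The eigenvalue on its lowest vector is $(-1)^j\epsilon$.

For an adapted triple, $\fg$ is a sum of strings on which $s$ acts by a scalar $\sigma$. On such a string the eigenvalues of $\zeta$ run from $\sigma-j/2$ to $\sigma+j/2$. Since $\fg$ is self-dual, the set of types $(j,\sigma,\epsilon)$ that occur is invariant under
\begin{equation}\label{dual}
(j,\sigma,\epsilon)\longmapsto(j,-\sigma,(-1)^j\epsilon).
\end{equation}
Injectivity and surjectivity in the definition of $\Omega$ give, respectively,
\begin{equation}\label{ineq}
\epsilon=+1\ \Rightarrow\ \sigma\le-j/2,\qquad (-1)^j\epsilon=-1\ \Rightarrow\ \sigma\le j/2+1.
\end{equation}
Combining \eqref{dual} and \eqref{ineq}, we obtain for every adapted triple:
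\begin{itemize}
\item[(S1)] Even strings with $j>0$ have sign $-1$.
\item[(S2)] Strings with $j=0$ and sign $+1$ have $\sigma=0$.
\item[(S3)] All even strings satisfy $|\sigma|\le j/2+1$.
\end{itemize}

\begin{lemma}\label{luna}
Let $e\ne0$ have closed $H_0$-orbit in $\Omega$, with stabilizer $C_0$. Then $C_0$ centralizes the adapted triple, and strings with $j>0$ and sign $+1$ have $\sigma<-j/2$. Moreover the action map
\[
H_0\times_{C_0}(e+\fm_1^f)\longrightarrow\Omega
\]
is an isomorphism.
\end{lemma}
\begin{proof}
The orbit is affine, so $C_0$ is reductive by Matsushima's criterion. The highest vectors of positive weight in $\fh_0$ span an ideal of $\operatorname{Lie}C_0$ consisting of nilpotent elements. This ideal must vanish, which gives the strict inequality. Two choices of $h$ differ by an element of this ideal. So the adapted triple is unique, and $C_0$ fixes it.

Since $\fm_1=[\fh_0,e]\oplus\fm_1^f$, the action map to $\fm_1$ is \'etale at $[1,e]$. The element $s\in\operatorname{Lie}C_0$ acts on $\fm_1^f$ with eigenvalues $1+j/2>0$. So every orbit in the source has $[1,e]$ in its closure. It follows that the map lands in $\Omega$ and that invariant regular functions on the source are constant. As the map is dominant, the same holds on $\Omega$.

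The map sends the closed orbit of $[1,e]$ injectively onto a closed orbit. By Luna's fundamental lemma \cite{Lu} it is, over saturated neighbourhoods of these orbits, the base change of the map between the categorical quotients. Both quotients are points, so it is an isomorphism.
\end{proof}

\begin{lemma}\label{odd}
Let $\fg=U^-\oplus\fl\oplus U^+$ be a $\theta$-stable grading in degrees $-1,0,1$ with $U^+\neq0$. Let $(e,h,f)$ be a normal triple in $\fl$ satisfying \textup{(S1)}. Suppose that all strings in $U^+$ are odd of sign $-1$. Then $G$ is Hermitian and $e\in\fm^+\cup\fm^-$.
\end{lemma}
\begin{proof}
Let $d$ be the grading element. The automorphism $\theta$, the circle $\exp(i\R\ad d)$ and the $\mathrm{SU}(2)$ of the triple generate a compact group. Choose a compact real form of $\fg$ invariant under it. This gives an invariant Hermitian product and an antilinear map $x\mapsto x^*$ that exchanges $U^+$ and $U^-$, with $(\ad x)^*=\ad x^*$.

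Let $M\subset U^+$ be a string, of highest weight $j$. We show that $j=1$. Let $P$ be the orthogonal projection onto $M$, and let $\omega$ be the $\mathfrak{sl}_2$-invariant symplectic form on $M$. The map
\[
\kappa\colon\fl\to\End M,\qquad \kappa(x)=P\circ\ad x|_M,
\]
commutes with $\mathfrak{sl}_2$ and with $\theta$. The irreducible summands of $\End M$ have highest vectors $(\ad e)^l$ for $0\le l\le j$, of weight $2l$ and sign $(-1)^l$. Those with $l$ odd make up $\mathfrak{sp}(M,\omega)$. By (S1), those with $l>0$ even do not occur in $\kappa(\fl)$. Hence $\kappa(\fl)\subset\C\oplus\mathfrak{sp}(M,\omega)$.

Fix $0\neq b\in M$. For $u\in M$ put $T_u=\kappa([u,b^*])$ and $\lambda(u)=2\tr T_u/\dim M$. Then
\[
\omega(T_uv,w)-\omega(T_uw,v)=\lambda(u)\,\omega(v,w)\qquad(u,v,w\in M).
\]
Since $U^+$ is abelian, $T_uv=T_vu$. So the cyclic sum of the left side vanishes, which gives $\lambda\wedge\omega=0$. For an orthonormal basis $(x_i)$ of $M$, the relations $[b,x_i]=0$ give
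\[
\tr T_b=\sum\langle[b,[b^*,x_i]],x_i\rangle=\sum\|[b^*,x_i]\|^2.
\]
This is positive: $[b^*,b]\ne0$, because the nonzero nilpotent operator $\ad b$ is not normal. Thus $\lambda\ne0$, and $\lambda\wedge\omega=0$ forces $\dim M=2$.

So all strings in $U^+$ have $(j,\epsilon)=(1,-1)$. By duality those in $U^-$ have $(j,\epsilon)=(1,+1)$. The space $U^-+[U^+,U^-]+U^+$ is a nonzero $\theta$-stable ideal, so $\fl$ is a quotient of $U^+\otimes U^-$. Its strings therefore have $(j,\epsilon)=(2,-1)$ or $(0,+1)$. On these four kinds of strings, $(h+d)/2$ acts by $0$ on the vectors in $\fh$ and by $\pm1$ on those in $\fm$. It is thus a nonzero central element of $\fh$, and $e$ is an eigenvector for it.
\end{proof}

\begin{proposition}\label{dich}
Let $e\in\Omega$ have closed orbit. Then either $G$ is Hermitian and $\fm_1$ lies in $\fm^+$ or in $\fm^-$, or $e\neq0$ and its adapted triple is magical.
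\end{proposition}
\begin{proof}
If $e=0$, then $\fh_k=0$ for $k>0$, hence for all $k\ne0$. So $\zeta$ is central in $\fh$, and the first alternative holds. Now let $e\ne0$.

\emph{Suppose all strings are even.} An element $x\in\fc\cap\fm$ sends a highest vector of positive weight to a highest vector of the same weight and opposite sign. By (S1), $x$ therefore kills all strings with $j>0$. These strings generate a subalgebra normalized by $\fc$. That subalgebra is a nonzero $\theta$-stable ideal, so it is $\fg$, and $x=0$. Thus $\fc\subset\fh$, and by (S1) the triple is magical.

\emph{Suppose there are odd strings.} Let $\fl$ be the sum of the even strings. Let $U^+$ and $U^-$ be the sums of the odd strings of sign $-1$ and $+1$ respectively. By Lemma~\ref{luna} and \eqref{dual},
\begin{equation}\label{strict}
\sigma>j/2\ \text{ on }U^+,\qquad \sigma<-j/2\ \text{ on }U^-.
\end{equation}
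So $\zeta$ is positive on $U^+$ and negative on $U^-$. These two spaces are isotropic and dual to each other under $\B$.

We claim that $U^\pm$ is abelian. Take two strings in $U^\pm$, of highest weights $j$ and $j'$. Their tensor product has summands of highest weight $j''=j+j'-2l$ with $l\ge0$, and on it $|\sigma|>(j+j')/2$. The summand with $l=0$ has sign $+1$, so the bracket kills it by (S1). For $l\ge1$ we have $|\sigma|>j''/2+1$, so the bracket kills the summand by (S3). This proves the claim.

Now $[\fl,U^\pm]$ lies in $U^+\oplus U^-$ by parity. It is orthogonal to $U^\pm$ by the claim, so it lies in $U^\pm$. Hence $\fg=U^-\oplus\fl\oplus U^+$ is a grading.

Lowest vectors in $U^+$ lie in $\fh$, and $\zeta$ is negative on $U^-$. So $\fm_1^f\subset\fl$. Let $e'\in e+\fm_1^f$. Then $e'$ is a nonzero element of $\Omega\cap\fl$, and it has an adapted triple in $\fl$, which satisfies (S1). As $\zeta$ is positive on $U^+$, the map $\ad e'$ is injective on $U^+\cap\fh$. So all $e'$-strings in $U^+$ have sign $-1$. The trace of $\theta$ on such a string is $0$ if it is odd and $-1$ if it is even. The trace of $\theta$ on $U^+$ is $0$, as computed with the $e$-strings. Hence all $e'$-strings in $U^+$ are odd.

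By Lemma~\ref{odd}, $G$ is Hermitian and $e'\in\fm^+\cup\fm^-$. By Lemma~\ref{luna}, $\Omega\subset\fm^+\cup\fm^-$. Since $\Omega$ is dense in the vector space $\fm_1$, the first alternative holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
Take $(E,\varphi,\zeta)$ from Proposition~\ref{min}. If $\varphi=0$, we have type (I). Otherwise, the parallel section $\zeta$ reduces $E$ to a holomorphic $H_0$-bundle $E_0$, and $\varphi$ takes values in $\Omega$ at every point. Choose $e\in\Omega$ with closed orbit and apply Proposition~\ref{dich}.

In the first alternative $H_0$ preserves $\fm^+$, so it fixes $z$. The centralizer of $z$ in $G_\C$ is connected with Lie algebra $\fh$. So $H_0\subset H^0$, the representation takes values in $G^0$, and we have type (II).

In the second alternative, let $H_0\times\C^*$ act on $\Omega$ by $(a,t)x=t^2\Ad(a)x$. The stabilizer of $e$ is $\{(c\,t^{-h},t):c\in C_0\}\cong C_0\times\C^*$, and it preserves $e+\fm_1^f$. So the retraction $\Omega\to H_0e$ given by Lemma~\ref{luna} is equivariant for this action. Now $\varphi$ is a section of the $\Omega$-bundle associated with $E_0\times K_X^{1/2}$. Its retraction is a holomorphic reduction to $C_0\times\C^*$, in which $\varphi=e+q$ with $q$ valued in $\fm_1^f$. This is Slodowy form, so the component is Cayley by Remark~\ref{slod}.

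By (S2), $s$ is central in $\fc$. Unless $\fg_\R\cong\so(p,p+1)$, (F3) gives $s=0$. Then $\fm_1^f=0$ and $q=0$, so $\rho$ is twisted Fuchsian.
\end{proof}

\section{The holomorphic locus is connected}\label{s:hol}

In this section and the next, $G$ is connected, adjoint and Hermitian. We use the notation of Section~\ref{s:herm}.

\begin{proposition}\label{conn}
Let $c\in\pi_1G$. In tube type assume $|\tau(c)|<r(2g-2)$. Then the stack of semistable $G$-Higgs bundles of type $c$ with $\varphi$ valued in $\fm^+$ is irreducible or empty. The same holds for $\fm^-$.
\end{proposition}

The two cases are symmetric. Let $\cN$ be the algebraic stack of all pairs $(E,\varphi)$ of type $c$ with $\varphi$ valued in $\fm^+$. Assume that its semistable locus $\cN^{ss}$ is nonempty. The deformation complex of a pair is
\[
F^\bullet\colon\ E(\fh)\xrightarrow{\ \ad\varphi\ }E(\fm^+)\otimes K_X.
\]
Let $\cN^\circ\subset\cN$ be the open substack where $\varphi$ lies in $O$ at the generic point of $X$. There the cokernel of $F^\bullet$ is torsion. So $\HH^2(F^\bullet)=0$ and $\cN^\circ$ is smooth. A smooth connected stack is irreducible, so the proposition follows from the next two lemmas.

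\begin{lemma}
$\cN^\circ\cap\cN^{ss}$ is dense in $\cN^{ss}$.
\end{lemma}
\begin{proof}
Let $\mathcal Y$ be an irreducible component of $\cN^{ss}$, with its reduced structure. Locally on the smooth stack of $H$-bundles, the cohomology of $E(\fm^+)\otimes K_X$ is computed by a map of vector bundles $W^0\to W^1$. Then $\cN$ is cut out of the total space of $W^0$ by $\rk W^1$ equations. Hence $\dim\mathcal Y\ge-\chi(F^\bullet)$.

There are finitely many orbits. So on a dense open subset of $\mathcal Y\times X$ the universal Higgs field lies in a single orbit $O_1$. Take a general point $(E,\varphi)$ of $\mathcal Y$, and let $Q$ be the cokernel of $F^\bullet$ modulo torsion. Its generic fibre is the normal space to $O_1$. Define a subcomplex $F_1^\bullet$ by the exact sequence $0\to F_1^\bullet\to F^\bullet\to Q[-1]\to0$.

A first-order deformation inside $\mathcal Y$ keeps the generic value of $\varphi$ in $O_1$. So it maps to zero in $H^0(Q)$, and it lies in $\HH^1(F_1^\bullet)$. Also $\HH^0(F_1^\bullet)=\HH^0(F^\bullet)$, and $\HH^2(F_1^\bullet)=0$ because $F_1^\bullet$ has torsion cokernel. With Lemma~\ref{chi} this gives
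\[
\dim\mathcal Y\le-\chi(F_1^\bullet)=-\chi(F^\bullet)-\chi(Q)\le-\chi(F^\bullet)-(g-1)\rk Q.
\]
Thus $Q=0$ and $O_1=O$.
\end{proof}

\begin{lemma}
$\cN^\circ$ is connected.
\end{lemma}
\begin{proof}
Stability plays no role here. Since $H$ contains the scalars, we absorb $K_X$ into $E$ and regard $\varphi$ as a section of $E(\fm^+)$. By the existence of Kuranishi slices, a continuous path of pairs in $\cN^\circ$ on a fixed smooth bundle stays in one component.

\emph{Step 1: general position.} Let $(E,\varphi)\in\cN^\circ$. Around each of the finitely many points where $\varphi\notin O$, choose a small disc and trivialize $E$ there. On an annulus around its boundary, the bundle map $\fh\to\fm^+$, $\xi\mapsto[\xi,\varphi]$, is surjective, so it has a holomorphic splitting. For small constant $v\in\fm^+$, the inverse function theorem then gives holomorphic maps $a_v$ from a thinner annulus to $H$, with $a_0=1$ and $a_v\varphi=\varphi+v$. Replace $\varphi$ by $\varphi+v$ on the disc and reglue by $a_v$. This is a deformation within $\cN^\circ$.

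By Sard's theorem we may thus assume that $\varphi$ is transverse to all orbits. In particular it misses those of codimension at least $2$. If $G$ is not of tube type, $\varphi$ now lies everywhere in $O$. In tube type it leaves $O$ only at points $x_1,\dots,x_n$, where it meets $O'$ transversally. By (F5), $n=r(2g-2)-|\tau(c)|>0$.

Near each $x_i$, in any holomorphic coordinate $w$ centred there, the pair is isomorphic to the model
\[
\varphi_0(w)=e_1+\dots+e_{r-1}+we_r.
\]
Indeed, $(a,w)\mapsto a\varphi_0(w)$ is a submersion $H\times\C\to\fm^+$ at $(1,0)$. So $\varphi$ is gauge equivalent to $\varphi_0(wu(w))$ for a unit $u$, and the one-parameter group of $h_r$ absorbs $u$.

\emph{Step 2: reduction to topology.} For a fixed smooth pair $(E,\varphi)$, the holomorphic structures on $E$ that make $\varphi$ holomorphic form an affine space. So smoothly isomorphic pairs lie in the same component. If $G$ is not of tube type, $O$ is $2$-connected. Then any two $O$-valued sections of one smooth bundle are homotopic, hence gauge equivalent, and we are done.

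Assume tube type from now on. We may also transport a pair along any isotopy of $X$ that is holomorphic near the $x_i$. To see this, use a partition of unity to choose a connection for which $\varphi$ is holomorphic everywhere and parallel outside small neighbourhoods of the $x_i$. Transporting this connection gives a path of holomorphic pairs. So, given two pairs as in Step 1, we may assume that they have the same points $x_i$.

\emph{Step 3: monodromy.} Let $L\subset H$ be the stabilizer of $e$. Over $X^*=X\setminus\{x_1,\dots,x_n\}$ a pair is an $L$-bundle. Consider the exact sequence
\[
\pi_2O\to\pi_1L\to\pi_1H\to\pi_1O\to\pi_0L\to1.
\]
The restriction of $\varphi_0$ to the unit circle generates $\pi_1O$. So $\pi_0L$ is cyclic, generated by $\exp(\pi ih_r)$. Note that this element is an automorphism of the model.

Each pair has a monodromy $H_1(X^*)\to\pi_0L$, which sends every puncture loop to this generator. The two monodromies thus differ by a class in $H^1(X;\pi_0L)$. Pushing $x_1$ around a simple closed curve changes the monodromy by the Poincar\'e dual of that curve, up to sign. So we may assume that the two $\pi_0L$-bundles are isomorphic. Fix an isomorphism between them.

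\emph{Step 4: the last obstruction.} Over small discs $\Delta_i\ni x_i$, choose isomorphisms of the two pairs that induce the fixed isomorphism. This is possible, since we can compose with powers of $\exp(\pi ih_r)$. Over $X^*$, the fibrewise isomorphisms that induce the fixed one form a bundle with connected fibre $L^0$. The complement of the open discs retracts onto a graph containing $\partial\Delta_2,\dots,\partial\Delta_n$ and all of $\partial\Delta_1$ except a short arc. Our isomorphisms extend over this graph, and then over the complement of the interior of $\Delta_1$.

The discrepancy on $\partial\Delta_1$ is an automorphism $u$ of the model over that circle. It is the identity off the arc, and along the arc it traces a loop $\ell$ in $L$. The two $H$-bundles have the same topological type, so $\ell$ is trivial in $\pi_1H$ and comes from $\pi_2O$. It suffices to deform $u$ to an automorphism that extends over $\Delta_1$. If $\pi_2O=0$, then $u$ deforms to the identity.

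Otherwise $\fg_\R\cong\mathfrak{sp}_{2r}\R$ with $r\ge2$, and the model is the quadratic form $y_1^2+\dots+y_{r-1}^2+wy_r^2$. Here $\pi_2O=\pi_1\mathrm{SO}_r$, so we may take $\ell$ in the $\mathrm{SO}_2$ of the last two variables. The two isotropic lines of $y_{r-1}^2+wy_r^2$ are exchanged as $w$ goes around the circle. So $u$ is described by its eigenvalue $\exp\lambda(t)$ on one of them, where $t=\arg w\in\R$ and
\[
\lambda(t+2\pi)+\lambda(t)=2\pi ik\quad\text{for a fixed }k\in\Z.
\]
Deform $\lambda$ linearly to the constant $\pi ik$. This deforms $u$ to $\pm1$ on the last two variables, which extends over $\Delta_1$. So the two pairs are smoothly isomorphic.
\end{proof}

\section{Elliptic simple closed curves}\label{s:ell}

\begin{proposition}\label{ell}
Let $c\in\widetilde Z$.
\begin{itemize}
\item[(a)] If $|\tau(c)|<r(2g-2)$, then $c=\prod_{i=1}^g[a_i,b_i]$ in $\widetilde G$ with $a_1\in\widetilde K$. One can arrange that $\Ad a_1$ has finite order, and one can arrange that it has infinite order.
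\item[(b)] If $G$ is not of tube type and $|\tau(c)|=r(2g-2)$, then $c=\prod_{i=1}^g[a_i,b_i]$, where $a_1$ commutes with a connected subgroup containing $\widetilde Z$.
\end{itemize}
\end{proposition}

Put $t=\tau(c)/r\in\mathbb Q$. The diagonal triple gives a homomorphism $\widetilde{\mathrm{SL}}_2\R\to\widetilde G$, whose image we call $S$. The element $R(x)\in S$ comes from the lift of the rotation of the hyperbolic plane by $2\pi x$. Let $\widetilde C\supset\widetilde Z$ be the centralizer of $S$ in $\widetilde K$.

\begin{lemma}\label{sl2}
Let $|t|<2g-2$. For all $x$ in some nonempty open interval there are $A_i,B_i\in S$ with
\[
R(x)\,B_1R(-x-t)B_1^{-1}\prod_{i=2}^g[A_i,B_i]=1.
\]
\end{lemma}
\begin{proof}
Work in $\widetilde{\mathrm{SL}}_2\R$. The case $t=0$ is trivial, and the outer automorphism reduces us to $t>0$. Let $x,y>0$ with $x+y=2g-2-t$. A closed surface of genus $g-1$ has a hyperbolic metric with two cone points of angles $2\pi x$ and $2\pi y$, because the Gauss--Bonnet area $2\pi t$ is positive \cite{Tr}.

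Develop the unit tangent bundle of the punctured surface into $\mathrm{PSL}_2\R$. This gives a representation of its fundamental group in $\widetilde{\mathrm{SL}}_2\R$. The fibre goes to $R(1)$. The tangent lifts of small circles around the cone points go to conjugates $C_1$ of $R(x)$ and $C_2$ of $R(y)$. The punctured surface has Euler characteristic $2-2g$, so the relation in this group gives $C_1C_2\prod_{i\ge2}[A_i,B_i]=R(2g-2)$. Conjugate so that $C_1=R(x)$, and divide by the central element $R(2g-2)$.
\end{proof}

\begin{lemma}\label{twist}
For every $x\in\R$ there are $a,a'\in\widetilde C$ and $b\in\widetilde K$ such that $aa'$ is a commutator in $\widetilde C$ and
\begin{equation}\label{conj}
b\,(R(x)a)^{-1}b^{-1}=c\,R(-x-t)\,a'.
\end{equation}
If $x$ is rational, $\Ad(R(x)a)$ has finite order.
\end{lemma}
\begin{proof}
\emph{Tube type.} Here $\widetilde K=R(\R)\times K'$ with $K'$ compact and simply connected. So $c=R(t)u$ with $u$ central in $K'$. The automorphism $\nu=\exp\ad\frac\pi2(e-f)$ restricts to an involution of $\fk$ whose fixed algebra is $\operatorname{Lie}\widetilde C$. Choose a $\nu$-stable maximal torus of $K'$ with a $\nu$-stable Weyl chamber.

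Let $a$ be the exponential of the point of the fundamental alcove where, in each simple factor, all simple affine roots take the same value. This point is rational and is fixed by every symmetry of the alcove. It is fixed by $\nu$, so $a\in\widetilde C$. It is fixed by the action of the centre of $K'$ on conjugacy classes, so $bab^{-1}=u^{-1}a$ for some $b\in K'$. Then \eqref{conj} holds with $a'=a^{-1}$.

\emph{Non-tube type.} The stabilizer of $e$ in $H$ retracts onto its maximal compact subgroup $\widetilde C/\widetilde Z$. Since $O$ is $2$-connected, $\widetilde C/\widetilde Z\to K$ is an isomorphism on $\pi_0$ and $\pi_1$. So $\widetilde C$ is connected and simply connected. As $\widetilde Z$ has rank one, $\widetilde C$ is the product of $\R$ and a compact semisimple group, and the latter is $\widetilde C\cap\ker\tau$. By Got\^o's theorem \cite{Got},
\begin{equation}\label{goto}
\text{every element of $\widetilde C\cap\ker\tau$ is a commutator in $\widetilde C$.}
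\end{equation}

We need a Weyl group element $w$ of $K$ and a rational coweight $\xi_0$ with $\gamma_i(\xi_0)=0$ and $\gamma_i'(\xi_0)=1$ for all $i$, where $\gamma_i'=\gamma_i\circ w$. We find them in standard coordinates.
\begin{itemize}
\item For $\mathfrak{su}(p,q)$ with $p<q$, take $\gamma_i=\varepsilon_i-\delta_i$ and $\gamma'_i=\varepsilon_i-\delta_{i+1}$. These $2r$ roots are linearly independent, so $\xi_0$ exists.
\item For $\so^*(4r+2)$, take $\gamma_i=\varepsilon_{2i-1}+\varepsilon_{2i}$ and $\gamma_i'=\varepsilon_{2i}+\varepsilon_{2i+1}$. These are again independent.
\item For $\mathfrak e_{6(-14)}$, $\fm^+$ is a half-spin module of $\so_{10}$, in which $\gamma_1,\gamma_2$ have weights $\frac12(\varepsilon_1\pm(\varepsilon_2+\dots+\varepsilon_5))$. Let $w$ change the signs of $\varepsilon_1$ and $\varepsilon_2$. Take $\xi_0=z/2-\varepsilon_1^*$, where $(\varepsilon_i^*)$ is the dual basis.
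\end{itemize}
Put $\xi=xz+t\xi_0$. Then $\gamma_i(\xi)=x$ and $\gamma_i(w\xi)=x+t$ for all $i$. So $\xi-xh/2$ and $w\xi-(x+t)h/2$ commute with the triple. Hence
\[
\exp(2\pi i\xi)=R(x)a,\qquad \exp(-2\pi i\,w\xi)=c\,R(-x-t)a'
\]
for some $a,a'\in\widetilde C$. If $b$ represents $w$, we get \eqref{conj}. Applying $\tau$ to \eqref{conj} gives $\tau(aa')=0$, so $aa'$ is a commutator by \eqref{goto}. In both cases the last assertion holds because the coweights used are rational.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ell}]
(a) Take the elements given by the two lemmas, and write $(aa')^{-1}=[p,q]$ in $\widetilde C$. Put
\[
a_1=R(x)a,\qquad b_1=B_1b,\qquad a_2=A_2p,\qquad b_2=B_2q,
\]
and $a_i=A_i$, $b_i=B_i$ for $i\ge3$. Since $\widetilde C$ commutes with $S$,
\[
[a_1,b_1]=c\,R(x)B_1R(-x-t)B_1^{-1}\,aa',\qquad [a_2,b_2]=[A_2,B_2](aa')^{-1}.
\]
So the product of all the commutators is $c$. For rational $x$, $\Ad a_1$ has finite order. For irrational $x$ it has infinite order, since it multiplies $e$ by $\exp(2\pi ix)$.

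(b) Here $t=\pm(2g-2)$. A Fuchsian representation gives $R(t)=\prod_{i=1}^g[A_i,B_i]$ in $S$. The element $R(t)$ is central, so $R(-t)c=[p,q]$ in $\widetilde C$ by \eqref{goto}. Replace $A_2,B_2$ by $A_2p,B_2q$. Then $a_1=A_1$ commutes with the connected group $\widetilde C$.
\end{proof}

\section{Proofs of the main theorems}

\begin{lemma}\label{pos}
Cayley components are positive.
\end{lemma}
\begin{proof}
This is stated in the introduction of \cite{Cay}, and here is a short derivation. By (F4) we may assume that $\fg_\R$ is neither Hermitian nor $\so(p,p+1)$. By (F3) and Theorem~\ref{E}, a Cayley component then contains a twisted Fuchsian representation. So it is positive by (F4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
First let $G$ be adjoint. By Theorem~\ref{E} and Lemma~\ref{pos}, a non-positive component contains a representation of type (I) or (II). Its invariant $c$ lies in the stated set, by the Milnor--Wood inequality and (F4).

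\emph{Injectivity.} If $G$ is not Hermitian, or if $\tau(c)=0$, the type is (I), by (F5). Representations in $K$ with invariant $c$ form a connected set \cite{Ra,AB}. If $\tau(c)\ne0$, the type is (II), and the sign of $\tau(c)$ decides between $\fm^+$ and $\fm^-$. All such representations lie in one component, by Proposition~\ref{conn}, (F1) and (F2).

\emph{Surjectivity.} If $G$ is not Hermitian, $\widetilde K$ is compact and semisimple. By Got\^o's theorem, $c=[a_2,b_2]$ in $\widetilde K$. Take $a_1\in\widetilde K$ arbitrary and all other generators trivial. If $G$ is Hermitian, use Proposition~\ref{ell}. None of these representations is positive. Indeed, a representation with $\rho(a_1)\in K$ is not both discrete and faithful, and Hermitian groups that are not of tube type have no positive structure.

\emph{Covers.} Now let $G$ have centre $Z$, and let $\bar G=G/Z$. Then $\Hom(\pi,G)$ is a principal $\Hom(\pi,Z)$-covering of $\{\rho\in\Hom(\pi,\bar G):o(\rho)\in\pi_1G\}$. We must show that the preimage of a non-positive component $\bar\cC$ is connected. The abelian group $\Hom(\pi,Z)$ permutes the components of this preimage transitively, so they have a common stabilizer.

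Fix any standard generating system of $\pi$. By the adjoint case, $\bar\cC$ contains one of the representations just constructed. For it, the element $a_1\in\widetilde G$ commutes with a connected subgroup $T\supset\widetilde Z$. (If $a_1\in\widetilde K$, take for $T$ the preimage of a maximal torus of $\widetilde K/\widetilde Z$ containing the image of $a_1$.) Multiplying $b_1$ on the right by a path in $T$ preserves the relation. So the stabilizer contains every homomorphism $\pi\to Z$ that is trivial on all generators except $b_1$. As the generating system varies, these homomorphisms generate $\Hom(\pi,Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By (F4), (iii) implies (i) and (ii). Suppose $\cC$ is neither positive nor maximal. By Theorem~\ref{A}, it contains all the representations with its invariant that were constructed above. These send $a_1$ into a compact subgroup. If $\rho(a_1)$ has finite order, $\rho$ is not faithful. If it has infinite order, the image of $\rho$ is not discrete. Both cases occur.
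\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
(1) One direction is Lemma~\ref{pos}. For the other, apply Theorem~\ref{E} to a positive component. Type (I) is impossible, and type (III) is Cayley. In type (II), $G$ is of tube type. The proof of Theorem~\ref{A} shows that all non-maximal representations of type (II) lie in non-positive components. So $\rho$ is maximal, and by (F5) its Higgs field lies everywhere in the open orbit. As in the proof of Theorem~\ref{E}, this is Slodowy form with $q=0$. Hence $\rho$ is twisted Fuchsian, and the component is Cayley.

(2) Cayley components and maximal components consist of discrete and faithful representations, by (1) and (F4). Any other component contains a representation of type (I) or (II). In the first case that representation is not both discrete and faithful. In the second case the component lies in $\Hom(\pi,G^0)$, and Theorem~\ref{B} applies.

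(3) and (4). Take two non-Cayley components with isomorphic topological $G$-bundles. Suppose one of them contains a representation of type (II). Then both lie in $\Hom(\pi,G^0)$. After conjugating one by an element of $G$, they have the same invariant in $\pi_1G^0$, and Theorem~\ref{A} applies. Otherwise both contain representations in $K$. The moduli space of flat $K$-bundles of fixed topological type is connected, also when $K$ is disconnected \cite{Ra,GO1}. So the two components agree in the character variety.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
The non-positive components are counted by Theorem~\ref{A}. For the non-Hermitian groups the entry is the order of $\pi_1G$. For $E_{6(-14)}$ and $E_{7(-25)}$, the map $\tau$ identifies $\pi_1G$ with $\frac23\Z$ and $\Z$ respectively, and $r=2$ and $3$.

By the proof of Theorem~\ref{C}, each positive component of an exceptional group contains a twisted Fuchsian representation. Fix a magical triple. Twisted Fuchsian representations whose $C$-bundles have the same topological type lie in one component. Different types give different components, by (F3).

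Since a magical triple determines $\theta$, the magical normal triples in one complex orbit are conjugate under $G_\C^\theta$. For the adjoint exceptional groups, $G_\C^\theta$ is connected except for $E_{7(7)}$ and $E_{7(-25)}$, where it has two components. So the principal triple gives one Hitchin component for each split group, and two for $E_{7(7)}$. For $E_{7(-25)}$ we have $C=F_4$, which gives one component for each sign of $\tau$. For the quaternionic forms of $F_4,E_6,E_7,E_8$ we have $C=\mathrm{SO}_3,\mathrm{PGL}_3,\mathrm{PSp}_6,F_4$, which gives $2,3,2,1$ components. For $F_{4(4)}$ these two components differ from the Hitchin component, because they contain representations with nontrivial centralizer.

For the three classical families, the number of maximal components for each sign of $\tau$ is $3\cdot2^{2g}$ \cite{GGM2}, $1$ \cite{BGG4} and $2^{2g+1}$ \cite{BGG3} respectively. All positive components are maximal, by the proof of Theorem~\ref{C} and the fact that twisted Fuchsian representations in Hermitian groups are maximal. Theorem~\ref{A} gives $2n(g-1)-1$, $4\lfloor n/2\rfloor(g-1)-1$ and $2(4g-5)$ non-maximal components.
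\end{proof}

\begin{remark}
Theorem~\ref{A} gives one maximal component of each sign for $E_{6(-14)}$. In \cite[Theorem 1.2]{GO2} two are stated, deduced from the two maximal components for $\mathrm{PSO}_0(2,8)$. However, a representation in $\mathrm{PSO}_0(2,8)$ lifts to the subgroup $\mathrm{Spin}_0(2,8)\cdot\mathrm U(1)$ of $E_{6(-14)}$ only if it lifts to $\mathrm{Spin}_0(2,8)$. This holds for just one of those two components.
\end{remark}

\end{document}
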